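\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=28mm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Real}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

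\begin{document}

\title[Müntz spaces]{Müntz spaces on $[0,1]$: subordinated projections, isomorphic type and Schauder bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the isomorphic type of every Müntz space in $L^p[0,1]$, $1\le p<\infty$, and in $C[0,1]$, with no gap condition on the exponents. For $1<p<\infty$ the space is complemented and isomorphic to $\ell^p$. In each of $L^1[0,1]$ and $C[0,1]$ exactly two types occur, according to whether or not the exponents are quasi-lacunary. In particular, every Müntz space has a Schauder basis. The proof uses the Koopman semigroup of dilations: the orthogonal projection onto the Müntz space is corrected by operators subordinated to this semigroup, among them Cesàro-Hardy operators.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper goes back to the theorem of Müntz and Szász. Let $\Lambda=\{\lambda_1<\lambda_2<\cdots\}$ be a real sequence tending to infinity. Write $M^p_\Lambda$ for the closed span of the monomials $x^{\lambda_n}$ in $L^p[0,1]$, where $1\le p<\infty$ and $\lambda_1>-1/p$, and $M^\infty_\Lambda$ for their closed span in $C[0,1]$, where $\lambda_1\ge0$. These spaces have infinite codimension exactly when
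\begin{equation}\label{eq:muntz}
\sum_{\lambda_n>0}\frac1{\lambda_n}<\infty,
\end{equation}
and they are then called \emph{Müntz spaces}. Their elements are real analytic on $(0,1)$ by work of J.~A. Clarkson and P. Erdős and of L. Schwartz; see \cite{BE}.

The study of their Banach space structure began with V.~I. Gurariy and V.~I. Matsaev \cite{GM}, who proved that the monomials form a basis of their span precisely when $\Lambda$ is lacunary. Call $\Lambda$ \emph{quasi-lacunary} if the number of its points in $[2^j,2^{j+1})$ is bounded in $j$. For such sequences $M^p_\Lambda$ is isomorphic to $\ell^p$, and $M_\Lambda^\infty$ to $c_0$; see the monograph of Gurariy and W. Lusky \cite{GL}. Other behaviour is possible, since D.~J. Newman \cite{Ne} constructed an uncomplemented Müntz space in $C[0,1]$, and I. Al Alam \cite{Al} one in $L^1[0,1]$. Two basic problems are left open in \cite{GL}, even for $\Lambda=\{n^2\}$. Does every Müntz space have a Schauder basis? Which Banach spaces occur as Müntz spaces?

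Several partial answers have appeared since. G. Godefroy \cite{Go} obtained strong forms of the approximation property. S.~V. Ludkowski and Lusky \cite{LL} showed that, for each $p$, one Müntz space contains complemented copies of all those satisfying the gap condition $\inf(\lambda_{n+1}-\lambda_n)>0$. Under the same condition, the existence of bases is asserted in \cite{Lu1,Lu2}, by means of Fourier approximation. Those papers are not used below. To our knowledge, the isomorphic classification has remained open for all $p\neq2$, and so has the basis problem for general exponents.

We solve both problems. Let $\PP_n$ be the space of analytic polynomials of degree at most $n$, with the norm of $L^p(\T)$, and put
\[
Z_p=\Big(\sum_{n\ge1}\PP_n\Big)_{\ell^p}\quad(1\le p<\infty),\qquad Z_\infty=\Big(\sum_{n\ge1}\PP_n\Big)_{c_0}.
\]
Theorem \ref{th:main} gives the following complete list, for every $\Lambda$ satisfying \eqref{eq:muntz}.
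\[
\begin{array}{c|c|c|c}
 & L^1[0,1] & L^p[0,1],\ 1<p<\infty & C[0,1]\\ \hline
\Lambda\text{ quasi-lacunary} & \ell^1 & \ell^p & c_0\\
\Lambda\text{ not quasi-lacunary} & Z_1 & \ell^p & Z_\infty
\end{array}
\]
The first row is the known one. It follows that every Müntz space has a basis (Corollary \ref{cor:basis}). We also decide exactly which Müntz spaces are complemented.

The method comes from the paper of L. Abadías, A. Mahillo and P.~J. Miana \cite{AMM}. They write the Cesàro-Hardy operators on $L^p[0,1]$ as averages of the Koopman semigroup $f(x)\mapsto e^{-r}f(e^{-r}x)$, and study them through the functional calculus of its generator $A$. This use of semigroups goes back to C.~C. Cowen \cite{Co}. In $L^2[0,1]$, the invariant subspaces of the semigroup are the monomial spaces of J. Agler and J.~E. McCarthy; see \cite{AM,AMM}. Müntz spaces are invariant for every $p$, so every subordinated operator $\psi(A)$ preserves them. Hence, if $\Pi$ is the orthogonal projection onto the Müntz space and $\sum_i\psi_i\widetilde\psi_i=1$, then
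\begin{equation}\label{eq:idea}
P=\sum_i\psi_i(A)\,\Pi\,\widetilde\psi_i(A)
\end{equation}
is, formally, another projection onto it. Some correction of $\Pi$ is needed. Indeed, when the exponents coalesce, $\Pi$ becomes a Laguerre partial sum, and these are uniformly bounded only for $4/3<p<4$ \cite{AW}. We choose the factors in \eqref{eq:idea} so that $P$ differs from a local Dirichlet kernel by a bounded operator. In $C[0,1]$ the factors $\psi_i(A)$ are built from Cesàro-Hardy operators whose parameters are the exponents themselves.

The kernel of $P$ is estimated by a saddle point analysis of a double contour integral, a standard technique in random matrix theory (see, for instance, \cite{BBP}). The final step uses the decomposition method of A. Pełczyński, and a device of J. Bourgain and Pełczyński for spaces of polynomials; see \cite{Wo}.

The sections are arranged as follows. Section \ref{sec:phase} introduces the semigroup, a Blaschke product and the contours attached to it. The kernel of $P$ is constructed in Section \ref{sec:kernels} and estimated in Section \ref{sec:estimates}. Section \ref{sec:poly} deals with spaces of polynomials. The classification and its consequences are proved in Section \ref{sec:main}.

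We close with some notation. Scalars are complex; for real scalars see Remark \ref{rem:real}. The exponent conjugate to $p$ is $p'$. When $p=\infty$, an $\ell^p$-sum means a $c_0$-sum. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ are independent of the variables and indices involved. We write $Y\prec W$ if $Y$ is isomorphic to a complemented subspace of $W$, that is, if some invertible operator on $Y$ factors through $W$. For $\rho,\sigma>0$ let
\[
R(\rho,\sigma)=\max(\rho/\sigma,\sigma/\rho).
\]
A positive function $G$ is \emph{moderate} if $G(\rho)\lesssim R(\rho,\sigma)^kG(\sigma)$ for some $k$. Throughout, $\rho=|z|$ and $\sigma=|w|$ whenever complex variables $z,w$ are present.

\section{The Koopman semigroup and the phase of a Müntz space}\label{sec:phase}

The isometry $f\mapsto e^{-t/p}f(e^{-t})$ carries $[0,1]$ to the half-line, and $x^\lambda$ to $e^{-(\lambda+1/p)t}$. Up to a scalar factor, the Koopman semigroup becomes $T(r)f(t)=f(t+r)$, with generator $A=d/dt$. The resolvents $(\lambda-A)^{-1}=\int_0^\infty e^{-\lambda r}T(r)\,dr$ correspond to the Cesàro-Hardy operators $f\mapsto x^{-\mu}\int_0^xu^{\mu-1}f(u)\,du$, where $\mu=\lambda+1/p$.

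We rename $\lambda_n+1/p$ as $\lambda_n$, and discard the exponent $0$ if $p=\infty$. Thus $\lambda_1>0$ from now on. Put $\LL^p=L^p(0,\infty)$ for $p<\infty$ and $\LL^\infty=C_0(0,\infty)$, and let
\[
X=\LL^p\cap\overline{\operatorname{span}}\{e^{-\lambda t}:\lambda\in\Lambda\},
\]
with closure in the $L^p$ norm. Then $X$ is isometric to $M^p_\Lambda$ if $p<\infty$, and to a subspace of codimension at most two in $M_\Lambda^\infty$ if $p=\infty$.

For $\xi>0$ define
\[
b(z)=\prod_{\lambda\in\Lambda}\frac{\lambda-z}{\lambda+z},\qquad
\vartheta(\xi)=\sum_{\lambda\in\Lambda}\frac{2\lambda}{\lambda^2+\xi^2},\qquad
\nu_\lambda(\xi)=\frac{4\lambda\xi^3}{(\lambda^2+\xi^2)^2},
\]
\[
\nu=\sum_{\lambda\in\Lambda}\nu_\lambda,\qquad N=1+\nu,\qquad \tau(\xi)=\frac{N(\xi)}\xi,\qquad\Theta(\xi)=\vartheta(\xi)+\frac1\xi .
\]
Then $b(z)b(-z)=1$, $(b'/b)(\pm i\xi)=-\vartheta(\xi)$, $\vartheta'=-\nu/\xi^2$ and $\Theta'=-\tau/\xi$. So $\Theta$ is a decreasing bijection of $(0,\infty)$. For $t>0$ we put
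\[
\xi_t=\Theta^{-1}(t),\qquad N_t=N(\xi_t),\qquad\tau_t=\tau(\xi_t),\qquad \Phi(t)=t\xi_t-\int_0^{\xi_t}\vartheta(\xi)\,d\xi .
\]
Thus $e^{i\Phi(t)}=e^{it\xi_t}b(i\xi_t)$ and $\Phi'(t)=\xi_t(1-1/N_t)$. We shall see that, near the point $t$, the functions of $X$ behave like functions of bandwidth $\xi_t$ on an interval of length $\tau_t$.

\begin{lemma}\label{lem:elem}
Let $R=R(\rho,\sigma)$. Then:
\begin{enumerate}[(i)]
\item $\nu_\lambda(\rho)\le R^3\nu_\lambda(\sigma)$, $N(\rho)\le R^3N(\sigma)$, $\tau(\rho)\le R^2\tau(\sigma)$ and $\tau\le2\Theta$.
\item $|\vartheta(\rho)-\vartheta(\sigma)|\le R^2\nu(\sigma)/\sigma$, and
\[
\min(1,\log R)\,(\tau(\rho)+\tau(\sigma))\lesssim|\Theta(\rho)-\Theta(\sigma)|\le R^2\tau(\sigma).
\]
\item $\#(\Lambda\cap[\xi/2,2\xi])\lesssim\nu(\xi)$, and a subset of $\Lambda$ with at most $k$ points in each interval $[2^j,2^{j+1})$ contributes $O(k)$ to $\nu$. In particular, $N$ is bounded if and only if $\Lambda$ is quasi-lacunary.
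\end{enumerate}
\end{lemma}
\begin{proof}
The function $\xi\nu_\lambda(\xi)$ increases, $\xi^{-3}\nu_\lambda(\xi)$ decreases, and $\nu/\xi\le2\vartheta$. This gives (i). Integrating $\vartheta'$ and $\Theta'$ gives (ii). Item (iii) holds because $\nu_\lambda(\xi)\asymp\min(\lambda/\xi,(\xi/\lambda)^3)$.
\end{proof}

Fix a small $\kappa>0$, to be specified in Lemma \ref{lem:contour}, and consider the sectors
\[
S=\{z\ne0:|\arg z|<\tfrac\pi2+2\kappa\},\qquad S_0=\{z\in S:|\arg z|>\tfrac\pi2-2\kappa\}.
\]
For $z\in S$ write $x=\Real z$, $x_-=\max(-x,0)$ and
\[
B(z)=\exp\big(-x\vartheta(\rho)+2(x_-/\rho)^3\nu(\rho)\big).
\]
Note that $|\log B(z)|\lesssim|x|\vartheta(\rho)$ and that $\vartheta(\rho)\to0$ as $\rho\to\infty$.

\begin{lemma}\label{lem:b}
Let $b_*$ be the product $b$ with at most two factors removed. On $S$,
\[
|b_*|\lesssim B,\qquad |b_*'+\vartheta(\rho)b_*|\lesssim B\,\tau(\rho),\qquad|b'+\vartheta(\rho)b|\lesssim B\,\nu(\rho)/\rho .
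\]
On $S_0$ we also have $|b'/b+\vartheta(\rho)|\lesssim\nu(\rho)/\rho$.
\end{lemma}
\begin{proof}
The logarithm of $|(\lambda-z)/(\lambda+z)|$ is $-\operatorname{artanh}y$, where $y=2\lambda x/(\lambda^2+\rho^2)$. This is at most $-y$ if $x\ge0$. If $x<0$, it is at most $|y|+|y|^3\le|y|+2(x_-/\rho)^3\nu_\lambda(\rho)$. Since $|y|\le1$, we get $|b_*|\lesssim B$, also when three factors are removed. If $b_\lambda$ denotes $b$ without its factor at $\lambda$, then
\[
b'(z)+\vartheta(\rho)b(z)=-\sum_\lambda b_\lambda(z)\frac{2\lambda(z^2+\rho^2)}{(\lambda+z)^2(\lambda^2+\rho^2)}.
\]
Here $|\lambda+z|\asymp\lambda+\rho$ on $S$, and $|b_\lambda|\asymp|b|$ on $S_0$. This proves the assertions on $b'$. The same identity applies to $b_*$, and removing two exponents changes $\vartheta(\rho)$ by at most $2/\rho$.
\end{proof}

Next we attach two contours to each $t>0$. Both are symmetric about the real axis and oriented upwards. Their upper halves contain the \emph{spiral}
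\[
z=i\xi_te^{(1+i\kappa)v},\qquad-1\le v\le1,
\]
followed by the \emph{outer ray} $\arg z=\frac\pi2+\kappa$, $\rho\ge e\xi_t$. In $\Gamma_t$ the two spirals are joined by an arc of the circle $\rho=\xi_t/e$ in the right half-plane. In $\Gamma_t^0$ they are joined to the origin by the \emph{inner rays} $|\arg z|=\frac\pi2-\kappa$. Put $B_t(z)=|e^{tz}|B(z)$.

\begin{lemma}\label{lem:contour}
If $\kappa$ is small enough, the following hold for all $t>0$.
\begin{enumerate}[(i)]
\item For every $k$, $\int_{\Gamma_t}R(\rho,\xi_t)^kB_t(z)\,|dz|\lesssim\xi_tN_t^{-1/2}$. The part of $\Gamma_t$ outside the spirals contributes $O(\xi_tN_t^{-2})$.
\item On the inner rays, $B_t(z)\lesssim e^{-cy}$, where $c>0$ and $y=\rho(\Theta(\rho)-t)\gtrsim N(\rho)$.
\item If $g$ is analytic and $|g|\le1$ on $\{z\in S_0:R(\rho,\xi_t)<10\}$, then
\[
\frac1{2\pi i}\int_{\text{\rm spirals}}e^{tz}b(z)g(z)\,dz=\frac{\xi_t}{\sqrt{2\pi N_t}}\Big(\sum_\pm e^{\pm i(\Phi(t)+\pi/4)}g(\pm i\xi_t)+O(1/N_t)\Big).
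\]
\end{enumerate}
\end{lemma}
\begin{proof}
We have
\[
\log B_t(z)\le x(t-\Theta(\rho))+2(x_-/\rho)^3\nu(\rho)+1,
\]
and we apply Lemma \ref{lem:elem}(ii) on each piece. On the spiral, $x=-\rho\sin\kappa v$, while $t-\Theta(\rho)$ has the sign of $v$ and modulus comparable to $|v|\tau_t$. On the outer rays, $x=-\rho\sin\kappa$ and $t-\Theta(\rho)\gtrsim\tau_t+\tau(\rho)$. In both cases the first term is of order $\kappa$ and absorbs the second, of order $\kappa^3$. Hence $B_t\lesssim e^{-cN_tv^2}$ on the spirals and $B_t\lesssim e^{-cN_t\rho/\xi_t}$ on the outer rays. On the arc and on the inner rays, $x\ge\rho\sin\kappa$ and $\Theta(\rho)-t\gtrsim\tau(\rho)$. Items (i) and (ii) follow.

For (iii), put $z=i\eta$ on the upper spiral. Then
\[
e^{tz}b(z)=e^{i\Phi(t)}(\eta/\xi_t)^ie^{iH(\eta)},\qquad H(\eta)=\int_{\xi_t}^\eta(t-\Theta(u))\,du .
\]
As a function of $v$, $H/N_t$ is analytic and uniformly bounded in a fixed complex neighbourhood of $[-1,1]$. Moreover $H(\xi_t)=H'(\xi_t)=0$ and $H''(\xi_t)=N_t/\xi_t^2$. Given the Gaussian bound above, Laplace's method yields the stated term with relative error $O(1/N_t)$, uniformly in $t$. The lower spiral is treated by conjugation.
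\end{proof}

\section{Subordinated reproducing kernels}\label{sec:kernels}

In this section we make \eqref{eq:idea} precise. The subordinated operators enter only through the symbol $\Omega(z,w)=\sum_i\psi_i(z)\widetilde\psi_i(-w)$, which has to satisfy
\begin{equation}\label{eq:one}
\Omega(z,-z)=1 .
\end{equation}

For $p<\infty$ we take, with principal square roots,
\begin{equation}\label{eq:omegap}
\Omega(z,w)=\frac{(-16zw)^{20}}{(\sqrt{-z}+\sqrt w)^{80}} .
\end{equation}
This is a constant multiple of $\int_0^\infty\psi(az)\psi(-aw)\,da/a$, where $\psi(z)=z^{20}e^{-\sqrt{-z}}$. It satisfies \eqref{eq:one}, and $|\Omega|\lesssim R(\rho,\sigma)^{-20}$ for $w\in S$ and $z\notin[0,\infty)$.

For $p=\infty$ we shall have to move $z$ across the positive axis. We therefore use only resolvents at points of $\Lambda$, whose poles are cancelled by zeros of $b$. Group the exponents in disjoint pairs $\alpha=\{\lambda,\lambda'\}$, each within one interval $[2^j,2^{j+1})$, leaving at most one exponent of each interval unpaired. For $j\in\Z$ put
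\[
\psi_\alpha(z)=\frac z{(\lambda-z)(\lambda'-z)},\qquad\nu_\alpha=\nu_\lambda+\nu_{\lambda'},\qquad \mu_j=\min\{\lambda\in\Lambda:\lambda\ge2^j\},
\]
\[
\omega_{j\alpha}=\frac{\nu_\alpha(2^j)}{N(2^j)},\qquad\omega_j=1-\sum_\alpha\omega_{j\alpha}.
\]
By Lemma \ref{lem:elem}(iii),
\begin{equation}\label{eq:weights}
0<\omega_j\lesssim1/N(2^j),\qquad 0\le 1-\omega_j\le\nu(2^j).
\end{equation}
Let $\phi(w)=c\int_w^\infty u^{19}(1+u)^{-40}du$, with $c$ such that $\phi(0)=1$. This is a rational function whose only pole is $-1$. Put $\phi_j(w)=\phi(w/2^j)$ and $\varphi_j=\phi_{j+1}-\phi_j$. Then $\sum_j\varphi_j=1$ off $(-\infty,0]$, and $|\varphi_j(w)|+|w\phi_j'(w)|\lesssim R(\sigma,2^j)^{-20}$ on $S$. We define
\begin{equation}\label{eq:omegainf}
\Omega(z,w)=\sum_{j\in\Z}\varphi_j(w)\Big(\sum_\alpha\omega_{j\alpha}\frac{\psi_\alpha(z)}{\psi_\alpha(-w)}+h_j(z,w)\Big),\qquad h_j=\omega_j\frac{\mu_j+w}{\mu_j-z}.
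\end{equation}
Again \eqref{eq:one} holds.

To bound \eqref{eq:omegainf}, note that $|\psi_\alpha(z)|^2\asymp\nu_\alpha(\rho)/(\lambda\rho)$ outside any sector around the positive axis. Also $\sum_j|\varphi_j(w)|\omega_{j\alpha}\lesssim\nu_\alpha(\sigma)/N(\sigma)$. So, for such $z$ and for $w\in S$, the Cauchy-Schwarz inequality bounds the sum of the moduli of the terms containing $\psi_\alpha$ by a multiple of
\begin{equation}\label{eq:CS}
\sqrt{\frac\sigma\rho}\,\sum_\alpha\frac{\sqrt{\nu_\alpha(\rho)\nu_\alpha(\sigma)}}{N(\sigma)}\le\Big(\frac{\sigma N(\rho)}{\rho N(\sigma)}\Big)^{1/2}.
\end{equation}
The terms containing $h_j$ contribute $O(1)$.

With either symbol, set
\[
\cB(z,w)=b(z)b(w)\Omega(z,w),\qquad\cA(z,w)=\frac{(\partial_z-\partial_w)\cB(z,w)}{z+w}.
\]
Since $\cB(z,-z)=1$, the function $\cA$ has no singularity on $z+w=0$. It is analytic for $w\notin(-\infty,0]$ and $z\notin(-\infty,-\lambda_1]$, with the further restriction $z\notin[0,\infty)$ if $p<\infty$. Accordingly, let $\Gamma_t^*=\Gamma_t^0$ if $p<\infty$ and $\Gamma_t^*=\Gamma_t$ if $p=\infty$.

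Let $\gamma$ and $\gamma'$ each consist of two rays with directions $e^{\pm i(\pi/2+\kappa)}$, issuing from $-\lambda_1/2$ and from $\lambda_1/4$ respectively. Orient them upwards. For $t,s>0$ define
\begin{equation}\label{eq:P}
P(t,s)=-\frac1{(2\pi i)^2}\int_\gamma\int_{\gamma'}e^{tz+sw}\frac{\cB(z,w)}{z+w}\,dw\,dz .
\end{equation}
On these contours $\Real(z+w)\le-\lambda_1/4$ and $\cB$ grows subexponentially. Hence $P$ is smooth, and it is real by symmetry. We write $Pf(t)=\int_0^\infty P(t,s)f(s)\,ds$, and similarly for other kernels.

\begin{proposition}\label{prop:kernel}
The kernel $P$ has the following properties.
\begin{enumerate}[(i)]
\item $\lim_{\delta\to0^+}\int_\delta^\infty P(t,s)e^{-\lambda s}ds=e^{-\lambda t}$ for $\lambda\in\Lambda$.
\item If $f$ is integrable with compact support in $(0,\infty)$ and $Pf\in\LL^p$, then $Pf\in X$.
\item $\displaystyle F(t,s):=(t-s)P(t,s)=\frac1{(2\pi i)^2}\int_{\Gamma_t^*}\int_{\Gamma_s}e^{tz+sw}\cA(z,w)\,dw\,dz$.
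\end{enumerate}
\end{proposition}
\begin{proof}
(i) Integration in $s$ replaces $e^{sw}$ by $e^{\delta(w-\lambda)}/(\lambda-w)$. Move $\gamma'$ to the line $\Real w=\lambda_1/4$. On this line and to its right, $|b(w)|\le1$ and $|\Omega|\le C(z)\sigma^{1/2}$, where $C(z)$ has polynomial growth on $\gamma$. So we may let $\delta\to0$ and then close the contour to the right. There is no pole at $w=\lambda$, because $b(\lambda)=0$. By \eqref{eq:one}, the pole at $w=-z$ leaves
\[
\frac1{2\pi i}\int_\gamma\frac{e^{tz}}{\lambda+z}\,dz=e^{-\lambda t}.
\]

(ii) We have $Pf(t)=\int_\gamma e^{tz}b(z)G(z)\,dz$, where $G$ is analytic and of polynomial growth on and to the left of $\gamma$. If $b$ is replaced by a partial product $b_n$, the integral is a finite combination of the $e^{-\lambda t}$, by residues. On $\gamma$ we have $|b_n|\le|b|$ and $b_n\to b$. So $T(r)Pf$ lies in the closed span of the exponentials for every $r>0$. Now let $r\to0$ and use the strong continuity of the semigroup.

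(iii) Write $(t-s)e^{tz+sw}=(\partial_z-\partial_w)e^{tz+sw}$ in \eqref{eq:P} and integrate by parts. The operator $\partial_z-\partial_w$ annihilates $1/(z+w)$, so we obtain the formula with contours $\gamma$ and $\gamma'$. These can be deformed independently within the domain of analyticity of $\cA$.
\end{proof}

To estimate $\cA$, put
\begin{align*}
d(\rho,\sigma)&=|\Theta(\rho)-\Theta(\sigma)|+\tau(\rho)+\tau(\sigma),\\
d_j(\rho)&=|\vartheta(\rho)-\vartheta(2^j)|+\tau(\rho)+2^{-j}\nu(2^j).
\end{align*}
Let $\Delta(\rho,\sigma)=R(\rho,\sigma)^{-20}d(\rho,\sigma)$ if $p<\infty$. If $p=\infty$, let
\begin{equation}\label{eq:Delta}
\Delta(\rho,\sigma)=\Big(\frac{\sigma N(\rho)}{\rho N(\sigma)}\Big)^{1/2}d(\rho,\sigma)+\sum_jR(\sigma,2^j)^{-10}\frac{\mu_j}{\mu_j+\rho}\,\frac{d_j(\rho)}{N(2^j)} .
\end{equation}
By Lemma \ref{lem:elem}, $\Delta$ is moderate in each variable, uniformly in the other, and $\Delta(\rho,\rho)\asymp\tau(\rho)$.

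\begin{lemma}\label{lem:amp}
For $z\in\Gamma_t^*$ and $w\in\Gamma_s$,
\[
|\cA(z,w)|\lesssim B(z)B(w)\frac{\Delta(\rho,\sigma)}{\rho+\sigma}.
\]
If $z,w\in S_0$ stay in slightly smaller sectors and $\rho\asymp\sigma$, then $a=\cA/(b(z)b(w))$ satisfies $|a|\lesssim N(\rho)/\rho^2$.
\end{lemma}
\begin{proof}
For $z,w\in S_0$ with $\rho\asymp\sigma$, the symbol $\Omega$ is analytic and bounded, and
\begin{equation}\label{eq:a}
a(z,w)=\frac{\big((b'/b)(z)-(b'/b)(w)\big)\Omega+(\partial_z-\partial_w)\Omega}{z+w}.
\end{equation}
The numerator is $O(\tau(\rho))$ by Lemma \ref{lem:b}, and it vanishes on $z+w=0$. The maximum principle gives the second assertion. This also proves the first one when $|z+w|$ is small compared with $\rho+\sigma$, since both points are then close to the imaginary axis.

It remains to show that $|(\partial_z-\partial_w)\cB|\lesssim B(z)B(w)\Delta$. For $p<\infty$ this follows from Lemma \ref{lem:b} and Cauchy's estimates for \eqref{eq:omegap}.

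Let $p=\infty$. Cancel the poles in $z$ by writing
\[
b(z)\psi_\alpha(z)=\frac{b_*(z)\,z}{(\lambda+z)(\lambda'+z)},\qquad\frac{b(z)}{\mu_j-z}=\frac{b_*(z)}{\mu_j+z},
\]
with the appropriate products $b_*$. By Lemma \ref{lem:b} and the computation \eqref{eq:CS}, the terms containing $\psi_\alpha$ give the first part of \eqref{eq:Delta}.

For the other terms put $g_j=\mu_j/(\mu_j+\rho)$ and $R=R(\sigma,2^j)$. Then $|b(z)h_j|\lesssim B(z)Rg_j/N(2^j)$ by \eqref{eq:weights}. There are three kinds of derivative to consider.

The derivatives of $b(z)/(\mu_j-z)$ and of $b(w)$ together multiply this bound by
\[
|\vartheta(\rho)-\vartheta(\sigma)|+\tau(\rho)+\nu(\sigma)/\sigma\lesssim R^2d_j(\rho).
\]

The derivative of $\mu_j+w$ multiplies it by at most $1/\mu_j$, and $1/\mu_j\lesssim d_j(\rho)$. Indeed, $1/\mu_j\le2\tau(\rho)$ if $\rho\le2\mu_j$. Otherwise the exponent $\mu_j$ alone contributes at least $1/(2\mu_j)$ to $\vartheta(2^j)-\vartheta(\rho)$.

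For the derivative of $\varphi_j$ we sum by parts: $\sum_j\varphi_j'h_j=\sum_j\phi_j'(h_{j-1}-h_j)$. We claim that
\[
|b(z)(h_{j-1}-h_j)|\lesssim B(z)R\,\nu(2^j)\Big(\frac{g_{j-1}}{N(2^{j-1})}+\frac{g_j}{N(2^j)}\Big).
\]
This is trivial unless $\nu(2^j)$ is small. In that case $\mu_{j-1}=\mu_j$ by Lemma \ref{lem:elem}(iii), and the claim follows from \eqref{eq:weights}. Since $|\phi_j'(w)|\lesssim2^{-j}R^{-19}$, all three contributions are bounded by the second part of \eqref{eq:Delta}.
\end{proof}

\section{Estimates of the kernels}\label{sec:estimates}

We call $t$ and $s$ \emph{near} if $R(\xi_t,\xi_s)\le2$, and \emph{far} otherwise. Near points satisfy $|t-s|\lesssim\tau_s\asymp\tau_t$. Far points satisfy $|t-s|\asymp d(\xi_t,\xi_s)$. Define
\[
M(t,s)=\frac{\sin(\Phi(t)-\Phi(s))}{\pi(t-s)}\quad\text{for near points},\qquad M(t,s)=0\quad\text{for far points},
\]
and put $E=P-M$.

\begin{theorem}\label{th:near}
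If $t$ and $s$ are near, then $|E(t,s)|\lesssim1/\tau_s$.
\end{theorem}
\begin{proof}
Write $\xi=\xi_s$, $N=N_s$ and $\e=|t-s|/\tau_s\asymp|\xi_t-\xi_s|/\xi$. We use Proposition \ref{prop:kernel}(iii).

By Lemmas \ref{lem:contour}(i) and \ref{lem:amp}, the part of the integral in which some variable is off the spirals is $O(1/N)$. This includes the inner rays when $p<\infty$. On them $B_t\lesssim N(\rho)^{-2}\lesssim R(\rho,\xi)^6N^{-2}$, and the power of $R$ is absorbed by the decay of $\Delta$.

On the spirals we apply Lemma \ref{lem:contour}(iii) in each variable to the amplitude $a=O(N/\xi^2)$. In \eqref{eq:a}, the term $(\partial_z-\partial_w)\Omega/(z+w)$ is $O(\xi^{-2})$, by \eqref{eq:one} and Cauchy's estimates. Also $\Omega(i\xi_t,-i\xi_s)=1+O(\e)$. Therefore
\[
a(i\xi_t,-i\xi_s)=\frac{N}{i\xi^2}\big(1+O(\e+1/N)\big),\qquad a(i\xi_t,i\xi_s)=\frac N{\xi^2}\,O(\e+1/N).
\]
The other two saddle points give the conjugate values. Adding the four terms,
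\[
F(t,s)=\frac1\pi\sin(\Phi(t)-\Phi(s))+O(\e+1/N).
\]
This proves the theorem when $|t-s|\ge1/\xi$, because then $1/N\le\e$.

Differentiating in $t$ multiplies the amplitude by $z$. Since $\Phi'(t)=\xi_t(1-1/N_t)$, the same argument gives
\[
\partial_t\Big(F(t,s)-\frac1\pi\sin(\Phi(t)-\Phi(s))\Big)=\xi\,O(\e+1/N).
\]
For $|t-s|\le1/\xi$ the right-hand side is $O(1/\tau_s)$, and we integrate from $t=s$.
\end{proof}

\begin{theorem}\label{th:far}
\begin{enumerate}[(i)]
\item If $p<\infty$, then $|E(t,s)|\lesssim\tau_s/(\tau_s+|t-s|)^2$ for all $t,s>0$.
\item If $p=\infty$, then $\sup_t\int_0^\infty|E(t,s)|\,ds<\infty$. These integrals converge uniformly for $t$ in a compact set. Moreover, $E(t,s)\to0$ as $t\to0$ or $t\to\infty$, uniformly for $s$ in a compact set.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem \ref{th:near} it suffices to consider far points.

(i) Put $R=R(\rho,\xi_s)$. Integrating first in $w$, we get
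\[
|F(t,s)|\lesssim\frac{\tau_s}{\sqrt{N_s}}\int_{\Gamma_t^0}R^{-18}B_t(z)\,|dz| .
\]
We claim that $|t-s|$ times the last integral is $O(\tau_s\xi_sN_s^{-1/2})$. Let $R_0=R(\xi_t,\xi_s)$. The spirals and outer rays contribute $O(R_0^{-18}\xi_tN_t^{-1/2})$ to the integral, and $|t-s|\le R_0^2\tau_s$, so their share is as claimed. On the inner rays, with $y$ as in Lemma \ref{lem:contour}(ii),
\[
|t-s|\le y/\rho+|\Theta(\rho)-s|\le(1+y)R^2\tau_s,\qquad(1+y)e^{-cy}\lesssim N(\rho)^{-1/2}\le R^{3/2}N_s^{-1/2}.
\]
Since $\int_0^\infty R^{-14}d\rho\lesssim\xi_s$, the claim follows. Thus $|t-s|^2|P(t,s)|\lesssim\tau_s$.

(ii) Now write $\rho=\xi_t$ and $\sigma=\xi_s$, so that $|ds|=N(\sigma)\sigma^{-2}d\sigma$. As $\Delta$ is moderate, Lemmas \ref{lem:contour}(i) and \ref{lem:amp} give
\begin{equation}\label{eq:row}
|P(t,s)|\,|ds|\lesssim\frac\rho{\rho+\sigma}\Big(\frac{N(\sigma)}{N(\rho)}\Big)^{1/2}\frac{\Delta(\rho,\sigma)}{d(\rho,\sigma)}\,\frac{d\sigma}\sigma .
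\end{equation}
The first part of \eqref{eq:Delta} contributes $\sqrt{\rho\sigma}/(\rho+\sigma)$, whose integral against $d\sigma/\sigma$ is a constant. For the second part, note that
\[
R(\sigma,2^j)^2d(\rho,\sigma)\gtrsim d(\rho,2^j)\gtrsim d_j(\rho)+2^{-j}.
\]
So its integral is bounded by a multiple of
\begin{equation}\label{eq:sum}
\sum_j\frac\rho{\rho+2^j}\,\frac{\mu_j}{\mu_j+\rho}\,\frac{\min(1,2^jd_j(\rho))}{\sqrt{N(2^j)N(\rho)}} .
\end{equation}
The terms with $2^j\ge\rho/2$ are dominated by a geometric series.

Group the remaining terms according to the value $\mu$ of $\mu_j$, and put $q=1+\rho/\mu$. For these $j$ we have $d_j(\rho)\lesssim\vartheta(2^j)-\vartheta(\rho)+1/\rho$. Each exponent is either smaller than $2^j$ or at least $\mu$. Hence
\[
2^jd_j(\rho)\lesssim a_j+2^jD,\qquad a_j=2^{-j}\sum_{\lambda<\mu}\lambda,\qquad D=\frac1\rho+\sum_{\lambda\ge\mu}\frac{2\rho^2}{\lambda(\lambda^2+\rho^2)}.
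\]
Within the group, $a_j$ is a geometric progression and $a_j\lesssim\nu(2^j)$. So
\[
\sum_j\frac{\min(1,a_j)}{\sqrt{N(2^j)}}\lesssim1.
\]
Comparing $D$ term by term with $N(\rho)$ gives $D\le N(\rho)q^2/\rho$. Since $2^j\le\min(\mu,\rho)\le2\rho/q$,
\[
\sum_j\min(1,2^jD)\le\sum_j(2^jD)^{1/2}\lesssim(qN(\rho))^{1/2}.
\]
Therefore the group contributes $O(q^{-1/2})$ to \eqref{eq:sum}. If $\mu_j\ne\mu_{j+1}$, then $\mu_j\in[2^j,2^{j+1})$. Thus, apart from the largest one, the values of $\mu$ lie in distinct dyadic intervals below $\rho$, and $\sum_\mu q^{-1/2}\lesssim1$. This proves the uniform bound.

The majorant in \eqref{eq:row} is moderate in $\rho$, which gives the locally uniform convergence. For $\sigma$ in a compact set, its density is bounded by a multiple of
\[
\frac\rho{\rho+1}\Big(\rho^{-1/2}+\sum_j2^{-8|j|}\frac{\mu_j}{\mu_j+\rho}\Big).
\]
This tends to zero as $\rho\to0$ or $\rho\to\infty$.
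\end{proof}

Consider the intervals $J_m=\{t:m\le5\log_2\xi_t\le m+5\}$, $m\in\Z$. Any two points of $J_m$ are near, and $|J_m|\asymp\tau_t$ for $t\in J_m$. Let $J_m^*$ be the set of points near some point of $J_m$. The sets $J_m^*$ have bounded overlap and $|J_m^*|\asymp|J_m|$. The next statement collects what is needed about $P$.

\begin{corollary}\label{cor:P}
Let $1\le p\le\infty$, and let $K\subset(0,\infty)$ be compact.
\begin{enumerate}[(i)]
\item $E$ is bounded on $L^p(0,\infty)$. If $p=\infty$ and $f\in\LL^\infty$, then $Ef$ tends to zero at $0$ and at $\infty$.
\item $P(t,\cdot)\in L^{p'}$ for every $t$, and $Pf=f$ for $f\in X$. Also $Pf\in X$ for every $f\in L^p$ with compact support in $(0,\infty)$.
\item The restriction map $X\to C(K)$ is compact.
\item If $p\in\{1,\infty\}$, then $\norm{1_KP1_{J_m}}+\norm{1_{J_m}P1_K}\to0$ as $m\to+\infty$.
\end{enumerate}
\end{corollary}
\begin{proof}
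For $p<\infty$, Theorem \ref{th:far}(i) shows that the transpose of $E$ is dominated by the Hardy-Littlewood maximal operator, which is bounded on $L^{p'}$. For $p=\infty$, item (i) follows from Theorem \ref{th:far}(ii).

By Theorem \ref{th:far} and the inequality $\tau_s\le2s$, the $L^{p'}$ norm of $P(t,\cdot)$ outside a large compact set is small, uniformly for $t\in K$. Hence $t\mapsto P(t,\cdot)$ is continuous with values in $L^{p'}$. So Proposition \ref{prop:kernel}(i) extends to $Pf=f$ on $X$, and (iii) follows from the Arzelà-Ascoli theorem.

If $f\in L^p$ has compact support, then $Mf$ is bounded with compact support. So $Pf\in\LL^p$ by Theorem \ref{th:far}, and Proposition \ref{prop:kernel}(ii) applies. Finally, (iv) follows from Theorem \ref{th:far}, because the intervals $J_m$ shrink to $0$.
\end{proof}

\section{Spaces of polynomials}\label{sec:poly}

We first record some properties of $Z_p$. The classical theorems quoted in the next proof can be found in \cite{Wo,Zy}. Let $\FF_n$ be the Fejér operator, with multiplier $(1-|j|/n)_+$, and let $\JJ_nh(z)=z^nh(1/z)$. The first is a contraction from the Hardy space $H^p$ into $\PP_n$, and the second is an isometry of $\PP_n$. The device of Bourgain and Pełczyński is the identity
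\begin{equation}\label{eq:BP}
\FF_n+\JJ_n\FF_n\JJ_n=I\quad\text{on }\PP_n .
\end{equation}

\begin{lemma}\label{lem:Z}
\begin{enumerate}[(i)]
\item Every countable $\ell^p$-sum $Y$ of spaces $\PP_{n_i}$ satisfies $Y\prec Z_p$. If $Y\prec Z_p\prec Y$ for a Banach space $Y$, then $Y\cong Z_p$.
\item $Z_p\cong\ell^p$ for $1<p<\infty$.
\item $Z_1$ and $Z_\infty$ have Schauder bases.
\item $Z_1\not\prec L^1[0,1]$ and $Z_\infty\not\prec C[0,1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The map $h(z)\mapsto h(z^k)$ embeds $\PP_n$ isometrically in $\PP_{kn}$. Averaging over the $k$th roots of unity is a contractive projection onto its range. So the degrees can be made distinct, which proves the first statement. In particular, the $\ell^p$-sum $W$ of countably many copies of $Z_p$ satisfies $W\prec Z_p\prec W$. By Pełczyński's decomposition method, every $Y$ with $Y\prec W\prec Y$ is isomorphic to $W$.

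(ii) The Marcinkiewicz-Zygmund inequalities show that $\PP_n\cong\ell^p_{n+1}$ uniformly in $n$.

(iii) The space $H^1$ has a basis \cite{Bi}, and so does the disc algebra \cite{Bo}. Let $G_k$ be the span of the first $k$ basis vectors, and let $Y$ be the $\ell^p$-sum of the $G_k$, each repeated infinitely often. Then $Y$ has a basis. Since polynomials are dense, a small perturbation shows that each $G_k$ is uniformly complemented in some $\PP_n$. By \eqref{eq:BP}, $\PP_n$ is uniformly complemented in the sum of two copies of $H^1$, or of the disc algebra, and hence in some $G_k\oplus G_k$. So $Y\cong Z_p$ by (i).

(iv) By Paley's theorem, the spaces $\PP_n\subset L^1(\T)$ contain uniformly complemented Euclidean subspaces of unbounded dimension. Grothendieck's theorem forbids this in $L^1$. If $Z_\infty\prec C[0,1]$, then the $\PP_n$ have bounded projection constants, so they are uniformly complemented in $C(\T)$. Averaging over rotations would then make the Dirichlet projections uniformly bounded, which is false.
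\end{proof}

We now compare the kernel $M$ on $J_m$ with an operator on the circle. Identify $J_m$ with $[0,\pi]\subset\T$ by an increasing affine map, and give $\T$ the corresponding multiple of Haar measure. Let $N$ stand for $N(2^{m/5})$. Fix a large constant $N_0$, and call $J_m$ \emph{large} if $N\ge N_0$. On the other intervals, $|M(t,s)|\lesssim1/|J_m|$.

Let $J_m$ be large. In the new variable $\Phi'\asymp N$ and $|\Phi''|+|\Phi'''|\lesssim N$. Extend $\Phi$, keeping these bounds, so that $u=e^{i\Phi}$ is a $C^3$ function on $\T$. Let $\Sigma$ be the Fourier multiplier $\operatorname{sgn}k$, and put
\[
\MM=\tfrac12(\bar u\,\Sigma\, u-u\,\Sigma\,\bar u).
\]
The kernel of $\MM$ is $\frac1{2\pi}\sin(\Phi(t)-\Phi(s))\cot\frac{t-s}2$. On $[0,\pi]^2$ it differs from $M$, and hence from $P$, by a uniformly bounded kernel.

Choose an integer $D\asymp N$ with $16D\le\min\Phi'$. Fix a smooth even function $v$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $i=0,1,2$, let $V_i$ be the multiplier $v(k/(2^iD))$. Finally, put
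\[
Q=I-uV_1\bar u-\bar uV_1u .
\]
The operators $V_i$ and $Q$ are uniformly bounded on every $L^p(\T)$.

\begin{lemma}\label{lem:local}
Let $1\le p\le\infty$, $g,h\in L^p(\T)$ and $h_\pm=V_1(u^{\mp1}g)$. Then
\[
g=Qg+uV_2h_++\bar uV_2h_- ,
\]
and, with constants independent of $m$,
\begin{enumerate}[(i)]
\item $\norm{\MM Qg}\lesssim\norm g$;
\item $\norm{\MM u^{\pm1}V_2h}\lesssim\norm h+\norm{\Sigma V_0h}$;
\item $\norm{h_\pm}+\norm{\Sigma h_\pm}\lesssim\norm g+\norm{\MM g}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The identity holds because $V_2V_1=V_1$. In what follows, $O(1)$ denotes a uniformly bounded operator. The kernel of $\Sigma(I-V_0)$ is $O(\min(|x|^{-1},D^{-1}x^{-2}))$, and $|\sin(\Phi(t)-\Phi(s))|\lesssim\min(1,D|t-s|)$. The product of these bounds is uniformly integrable, so
\[
\MM=\tfrac12(\bar u\,\Sigma V_0\,u-u\,\Sigma V_0\,\bar u)+O(1).
\]
Two integrations by parts show that the Fourier coefficients of $u^{\pm2}$ are $O(D^{-2})$ for $|k|\le16D$. Only these coefficients enter $V_iu^{\pm2}V_j$, so $\norm{V_iu^{\pm2}V_j}\lesssim1/D$. Since $\norm{\Sigma V_0}\lesssim\log D$ and $V_0=V_0V_1$, we obtain for $i=1,2$
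\[
\MM u^{\pm1}V_i=\mp\tfrac12u^{\pm1}\Sigma V_0+O(1),\qquad V_1u^{\mp1}\MM=\mp\tfrac12\Sigma V_0u^{\mp1}+O(1).
\]
The first relation gives (i) and (ii). The second gives (iii), because $\Sigma(V_1-V_0)=O(1)$.
\end{proof}

\section{Isomorphic type, bases and complementation}\label{sec:main}

Fix a smooth function $\chi\ge0$, supported in $[\frac32,\frac72]$, whose integer translates add up to $1$. Fix also a smooth function $\widetilde\chi$, equal to $1$ on $[\frac32,\frac72]$ and supported in $[1,4]$. Put $\chi_m(t)=\chi(5\log_2\xi_t-m)$, and define $\widetilde\chi_m$ in the same way. These functions have derivative $O(1/|J_m|)$. Their supports lie at distance comparable to $|J_m|$ from the complement of $J_m$.

The commutators of $M$ and $\MM$ with these cut-offs have kernels $O(1/|J_m|)$. So, for large $J_m$, $f\in\LL^p$ and $G\in L^p(\T)$,
\begin{align}
\norm{\chi_mf}+\norm{\MM(\chi_mf)}&\lesssim n_m(f):=\norm f_{L^p(J_m^*)}+\norm{Mf}_{L^p(J_m)},\label{eq:ana}\\
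\norm{M(\widetilde\chi_mG)}_{L^p(0,\infty)}&\lesssim\norm G+\norm{\MM G}.\label{eq:syn}
\end{align}
The function $M(\widetilde\chi_mG)$ is supported in $J_m^*$. If $f\in X$, then $Mf=f-Ef$. Hence, by Corollary \ref{cor:P}(i),
\begin{equation}\label{eq:nm}
\norm{(n_m(f))_m}_{\ell^p}\lesssim\norm f\qquad(f\in X),
\end{equation}
and the sequence belongs to $c_0$ if $p=\infty$.

\begin{proposition}\label{prop:upper}
For every $1\le p\le\infty$ we have $X\prec Z_p$. If $1<p<\infty$, or if $\Lambda$ is quasi-lacunary, then $P$ is a bounded projection of $\LL^p$ onto $X$.
\end{proposition}
\begin{proof}
If $1<p<\infty$, then $\MM$ is uniformly bounded by the theorem of M. Riesz. If $\Lambda$ is quasi-lacunary, then $|M(t,s)|\lesssim1/\tau_s$. In both cases $M=\sum_mM\chi_m$ is bounded on $L^p$, and the second assertion follows from Corollary \ref{cor:P}.

For the first assertion, let $f\in X$ and $g_m=\chi_mf$. If $J_m$ is large, form the trigonometric polynomials $h_\pm$ of Lemma \ref{lem:local} from $g_m$. Split each of them as $h_\pm'+h_\pm''$, the parts with non-negative and with negative frequencies. Define
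\[
\alpha_mf=(g_m,h_+',h_+'',h_-',h_-'').
\]
The first coordinate lies in $L^p(\T)$, or in $C(\T)$ if $p=\infty$. The other four lie in spaces isometric to some $\PP_n$. On this direct sum $Y_m$ define
\[
\beta_m(g,h_+',h_+'',h_-',h_-'')=\widetilde\chi_m\big(Qg+uV_2(h_+'+h_+'')+\bar uV_2(h_-'+h_-'')\big).
\]
If $J_m$ is not large, keep only the first coordinate and put $\beta_mg=\widetilde\chi_mg$. In both cases $\beta_m\alpha_mf=\chi_mf$.

Let $Y$ be the $\ell^p$-sum of the $Y_m$. By Lemma \ref{lem:local}(iii), \eqref{eq:ana} and \eqref{eq:nm}, the map $\alpha=(\alpha_m):X\to Y$ is bounded. For a finitely supported $y\in Y$ put $\beta y=P\sum_m\beta_my_m$, which lies in $X$ by Corollary \ref{cor:P}(ii). Lemma \ref{lem:local}(i), (ii) and \eqref{eq:syn} give
\[
\norm{\beta_my_m}+\norm{M\beta_my_m}\lesssim\norm{y_m}.
\]
The sets $J_m^*$ have bounded overlap and $E$ is bounded, so $\beta$ extends to a bounded operator $Y\to X$. Since $P(t,\cdot)\in L^{p'}$, we have $\beta\alpha f=Pf=f$.

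By Corollary \ref{cor:P}(iii), each map $f\mapsto g_m$ is compact on $X$. We may therefore replace the first coordinate $g_m$ by a Fejér mean $\FF_{k_m}g_m$, changing $\alpha_m$ by at most $\e2^{-|m|}$ in norm. For small $\e$, the modified operator $\beta\alpha$ is invertible. It factors through an $\ell^p$-sum of spaces $\PP_n$, and Lemma \ref{lem:Z}(i) finishes the proof.
\end{proof}

\begin{proposition}\label{prop:lower}
If $p\in\{1,\infty\}$ and $\Lambda$ is not quasi-lacunary, then $Z_p\prec X$.
\end{proposition}
\begin{proof}
Fix $n\ge1$ and $\e>0$. We claim that, whenever $N(2^{m/5})$ is large enough, there are operators $U:\PP_n\to L^p(J_m)$ and $W:L^p(J_m)\to\PP_n$ such that
\begin{equation}\label{eq:claim}
\norm{Uh}+\norm{MUh}\lesssim\norm h,\qquad\norm{Wf}\lesssim n_m(f),\qquad\norm{WPU-\FF_n}\le\e .
\end{equation}
The implied constants are independent of $n$ and $\e$, and $\norm W$ is bounded in terms of $n$ alone.

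Work on $\T$ as in Section \ref{sec:poly}. For an integer $k\ge1$ put $e_j(x)=e^{-i(j+1)kx}$, $0\le j\le n$, and define
\[
U(z^j)=\widetilde\chi_mue_j,\qquad Wf=\sum_{j=0}^n\Big(1-\frac jn\Big)\frac{\langle f,\chi_mue_j\rangle}{\langle\chi_m,1\rangle}\,z^j .
\]
Suppose that $(n+1)k\le D$. The first inequality in \eqref{eq:claim} follows from Lemma \ref{lem:local}(ii) and \eqref{eq:syn}, because $\Sigma=-I$ on the span of the $e_j$. Up to a bounded factor and isometries, $Wf$ is obtained from $V_1(\bar u\chi_mf)$ in three steps: take the part with negative frequencies, average over the $k$th roots of unity, and apply $\FF_n$. So the second inequality follows from Lemma \ref{lem:local}(iii) and \eqref{eq:ana}.

For the third, we compute with normalized Haar measure. One integration by parts shows that, in $L^2(\T)$,
\[
\Sigma(\widetilde\chi_me_j)=-\widetilde\chi_me_j+O(k^{-1/2}),\qquad\Sigma(u^2\widetilde\chi_me_j)=u^2\widetilde\chi_me_j+O(N^{-1/2}).
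\]
Thus $\MM(\widetilde\chi_mue_j)=\widetilde\chi_mue_j+O(k^{-1/2})$, and
\[
\langle\MM(\widetilde\chi_mue_j),\chi_mue_l\rangle=\delta_{jl}\langle\chi_m,1\rangle+O(k^{-1/2}).
\]
When $\MM$ is replaced by $P$, these numbers change by Fourier coefficients of the function
\[
\chi_m(t)\bar u(t)\,(P-\MM)(t,s)\,u(s)\widetilde\chi_m(s),
\]
which is uniformly bounded on $\T^2$. The choices $k=k_0(n+2)^r$, $0\le r<r_0$, involve disjoint sets of frequencies. By Bessel's inequality, for one of them all the changes are $O(r_0^{-1/2})$. Taking first $k_0$ and $r_0$ large, and then $N$ large, proves the claim.

By Lemma \ref{lem:elem}(iii), suitable indices $m$ exist and can be taken arbitrarily large. Choose inductively an interval $J_m$ and operators $U_{n,i}$, $W_{n,i}$ for each pair $(n,i)$ with $n\ge1$ and $i\in\{0,1\}$. By Corollary \ref{cor:P}(iv), the intervals can be taken so far apart that
\[
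\sum_{n,i}\norm{W_{n,i}PU_{n,i}-\FF_n}+\sum_{(n,i)\ne(n',i')}\norm{W_{n,i}PU_{n',i'}}<1 .
\]
Define
\[
\mathbf U(h_n)_n=P\sum_n(U_{n,0}h_n+U_{n,1}\JJ_nh_n),\qquad\mathbf Wf=(W_{n,0}f+\JJ_nW_{n,1}f)_n .
\]
As in the previous proof, \eqref{eq:claim} and \eqref{eq:nm} show that $\mathbf U:Z_p\to X$ and $\mathbf W:X\to Z_p$ are bounded. By \eqref{eq:BP}, $\norm{\mathbf W\mathbf U-I}<1$.
\end{proof}

\begin{theorem}\label{th:main}
Let $\Lambda$ satisfy \eqref{eq:muntz}.
\begin{enumerate}[(i)]
\item For $1<p<\infty$, $M^p_\Lambda$ is complemented in $L^p[0,1]$ and isomorphic to $\ell^p$.
\item If $\Lambda$ is quasi-lacunary, then $M^1_\Lambda\cong\ell^1$ and $M^\infty_\Lambda\cong c_0$. These spaces are complemented in $L^1[0,1]$ and $C[0,1]$ respectively.
\item If $\Lambda$ is not quasi-lacunary, then $M^1_\Lambda\cong Z_1$ and $M^\infty_\Lambda\cong Z_\infty$. These spaces are not isomorphic to any complemented subspace of $L^1[0,1]$ and $C[0,1]$ respectively.
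\end{enumerate}
\end{theorem}
\begin{proof}
We use Pełczyński's theorem that every infinite-dimensional complemented subspace of $\ell^p$ or $c_0$ is isomorphic to the whole space; see \cite{Wo}. Item (i) follows from it, Proposition \ref{prop:upper} and Lemma \ref{lem:Z}(ii).

In case (ii), complementation is given by Proposition \ref{prop:upper}. In its proof we may take $N_0>\sup N$, so that only the coordinates $g_m$ occur. Approximating them by step functions if $p=1$, or by piecewise linear functions if $p=\infty$, gives $X\prec\ell^1$ or $X\prec c_0$.

In case (iii), Propositions \ref{prop:upper} and \ref{prop:lower} and Lemma \ref{lem:Z}(i) give $X\cong Z_p$. The last assertion is Lemma \ref{lem:Z}(iv).

For $p=\infty$, passing from $X$ to $M^\infty_\Lambda$ adds at most two dimensions. This does not affect complementation. Nor does it change the isomorphic type $c_0$ or, by Lemma \ref{lem:Z}(i), the type $Z_\infty$.
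\end{proof}

Combining the theorem with Lemma \ref{lem:Z}(iii), we answer the basis problem.

\begin{corollary}\label{cor:basis}
Every Müntz space in $C[0,1]$ or in $L^p[0,1]$, $1\le p<\infty$, has a Schauder basis. For $1<p<\infty$ it has an unconditional basis.
\end{corollary}

\begin{remark}\label{rem:real}
The results also hold for real scalars, with $Z_p$ regarded as a real space. The kernel $P$ is real, so Proposition \ref{prop:upper} carries over by taking real parts. In Proposition \ref{prop:lower}, replace $U$ by $2\Real U$. The new terms are $\langle P(\widetilde\chi_m\bar u\bar e_j),\chi_mue_l\rangle$. With $\MM$ in place of $P$, they equal $\langle\chi_m\bar u^2\bar e_j,e_l\rangle+O(k^{-1/2})$, which is small by integration by parts. The difference between $P$ and $\MM$ is handled by the same choice of $k$, applied to two bounded functions at once.
\end{remark}

\begin{example}[Squares, cubes and slower sequences]
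The sequences $\{n^2\}$, $\{n^3\}$ and $\{n\log^2(n+1)\}$ satisfy \eqref{eq:muntz} and are not quasi-lacunary. Their Müntz spaces in $C[0,1]$ are therefore all isomorphic to $Z_\infty$, despite the different densities. They have bases, they are uncomplemented, and they are not isomorphic to $c_0$. In $L^p[0,1]$ with $1<p<\infty$, all three are complemented copies of $\ell^p$.
\end{example}

\begin{thebibliography}{99}

\bibitem{AMM} L. Abadías, A. Mahillo and P. J. Miana, \emph{Cesàro-Hardy operators on $L^p[0,1]$: fine spectrum, weighted Koopman semigroups, and invariant subspaces}, J. London Math. Soc. (2) \textbf{114} (2026), no.~6, e70779.

\bibitem{AM} J. Agler and J. E. McCarthy, \emph{Beurling's theorem for the Hardy operator on $L^2[0,1]$}, Acta Sci. Math. (Szeged) \textbf{89} (2023), 573--592.

\bibitem{Al} I. Al Alam, \emph{A Müntz space having no complement in $L_1$}, Proc. Amer. Math. Soc. \textbf{136} (2008), 193--201.

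\bibitem{AW} R. Askey and S. Wainger, \emph{Mean convergence of expansions in Laguerre and Hermite series}, Amer. J. Math. \textbf{87} (1965), 695--708.

\bibitem{BBP} J. Baik, G. Ben Arous and S. Péché, \emph{Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices}, Ann. Probab. \textbf{33} (2005), 1643--1697.

\bibitem{Bi} P. Billard, \emph{Bases dans $H$ et bases de sous-espaces de dimension finie dans $A$}, in: Linear Operators and Approximation (Oberwolfach, 1971), Birkhäuser, 1972, 310--324.

\bibitem{Bo} S. V. Bochkarev, \emph{Existence of a basis in the space of functions analytic in the disk, and some properties of Franklin's system}, Mat. Sb. \textbf{95} (1974), 3--18.

\bibitem{BE} P. Borwein and T. Erdélyi, \emph{Polynomials and Polynomial Inequalities}, Springer, 1995.

\bibitem{Co} C. C. Cowen, \emph{Subnormality of the Cesàro operator and a semigroup of composition operators}, Indiana Univ. Math. J. \textbf{33} (1984), 305--318.

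\bibitem{Go} G. Godefroy, \emph{Unconditionality in spaces of smooth functions}, Arch. Math. \textbf{92} (2009), 476--484.

\bibitem{GL} V. I. Gurariy and W. Lusky, \emph{Geometry of Müntz Spaces and Related Questions}, Lecture Notes in Math. 1870, Springer, 2005.

\bibitem{GM} V. I. Gurariy and V. I. Matsaev, \emph{Lacunary power sequences in the spaces $C$ and $L_p$}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{30} (1966), 3--14.

\bibitem{Lu1} S. V. Ludkowski, \emph{Approximation and Schauder bases in Müntz spaces $M_{\Lambda,C}$ of continuous functions}, J. Math. Anal. Appl. \textbf{441} (2016), 635--647.

\bibitem{Lu2} S. V. Ludkowski, \emph{Approximation in Müntz spaces $M_{\Lambda,p}$ of $L_p$ functions for $1<p<\infty$ and bases}, Mathematics \textbf{5} (2017), article 10.

\bibitem{LL} S. V. Ludkowski and W. Lusky, \emph{On the geometry of Müntz spaces}, J. Funct. Spaces (2015), article 787291.

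\bibitem{Ne} D. J. Newman, \emph{A Müntz space having no complement}, J. Approx. Theory \textbf{40} (1984), 351--354.

\bibitem{Wo} P. Wojtaszczyk, \emph{Banach Spaces for Analysts}, Cambridge University Press, 1991.

\bibitem{Zy} A. Zygmund, \emph{Trigonometric Series}, 2nd ed., Cambridge University Press, 1959.

\end{thebibliography}

\end{document}
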